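\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On the $\Gamma$-limit of the Bloch wall energy: periodic profiles, limits outside $BV$, and the optimality of weak one-dimensional walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
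\maketitle

\begin{abstract}
We find the full $\Gamma$-limit, on convex and more generally on strictly star-shaped planar domains, of the energies
\[
I_\e(m)=\int_\Om\frac1\e F(\e\nabla m,m)\,dx,\qquad m=(\nabla u,m_3):\Om\to S^2,
\]
where $F(\xi,m)$ is comparable to $|\xi|^2+m_3^2$ and symmetric in the third component. No $BV$ assumption is made on the limit. The $\Gamma$-limit is a line energy on the solutions of the eikonal equation of local class $B^{1/2}_{2,\infty}$, and its density is given by Poliakovsky's periodic cell formula. For the Bloch wall energy $F=|\xi|^2+m_3^2$ we also prove that the density equals $|m^+-m^-|^2$ for all sufficiently small jumps. This is the value conjectured by Ignat and Merlet, and we obtain it from a nonlocal calibration.
\end{abstract}

\section{Introduction}

\begin{definition}
For functionals $I_\e$ on a metric space, with values in $[0,+\infty]$, put
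\[
\underline I(m):=\sup_{\delta>0}\,\liminf_{\e\to0^+}\,\inf_{B_\delta(m)}I_\e,\qquad
\overline I(m):=\sup_{\delta>0}\,\limsup_{\e\to0^+}\,\inf_{B_\delta(m)}I_\e .
\]
These lower semicontinuous functionals are the lower and the upper $\Gamma$-limit. When they agree, their common value is the $\Gamma$-limit. In this paper the metric is that of $L^1$.
\end{definition}

For singular perturbation problems with a differential constraint, Poliakovsky proved an upper bound at $BV$ limits by means of periodic multidimensional profiles \cite{P1}, and a lower bound in terms of abstract profiles \cite{P2}. Two questions separate these bounds from a $\Gamma$-convergence theorem.
\begin{itemize}
\item[\bf(*)] Do periodic and abstract profiles have the same optimal cost?
\item[\bf(**)] What happens at limits of finite energy which are not in $BV$?
\end{itemize}
Question {\bf(*)} is posed in \cite{P1}, together with the conjecture that the abstract bound is the $\Gamma$-limit on $BV$. Without a differential constraint the answer is positive \cite{P2}. For gradients with two wells there are results under additional hypotheses on the potential \cite{CFL,Deu}. Question {\bf(**)} arises when the wells form a continuum. For the planar Aviles--Giga functional the bounds match on $BV$ \cite{ADM,CDL,JK,P0}, but the natural limit space is larger \cite{ADM}. See \cite{LLP} for a recent account of that problem.

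We answer both questions for the energies of Bloch walls. For an open set $\Om\subset\R^2$ let $\B(\Om)$ be the set of fields $m=(m',m_3):\Om\to S^2$ such that $m'=\nabla u$ for some function $u$. Set
\begin{equation}\label{energy}
I_\e(m;\Om):=\int_\Om\frac1\e F(\e\nabla m,m)\,dx\qquad\text{for }m\in\B(\Om)\cap H^1_{loc},
\end{equation}
and $I_\e=+\infty$ otherwise. We always assume that $F:\R^{3\times2}\times S^2\to\R$ is continuous, that it is unchanged when $m_3$ and the third row of $\xi$ change sign together, and that
\begin{equation}\label{growth}
\Lambda^{-1}\big(|\xi|^2+m_3^2\big)\le F(\xi,m)\le\Lambda\big(|\xi|^2+m_3^2\big).
\end{equation}
The main example is
\begin{equation}\label{bloch}
I_\e(m;\Om)=\int_\Om\e|\nabla m|^2+\frac1\e m_3^2\,dx .
\end{equation}
After a rotation of $m'$ by $90^\circ$ the constraint becomes $\Div m'=0$, and \eqref{bloch} is the exchange and anisotropy energy of a magnetization without volume charges.

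This model was studied by Ignat and Merlet \cite{IM}, who also allow a small, strongly penalized divergence. They proved a lower bound which is quadratic in the jump, and conjectured that the $\Gamma$-limit is
\begin{equation}\label{conj}
\int_{J_m}|m^+-m^-|^2\,d\Ha ,
\end{equation}
the cost of one-dimensional walls. They confirmed this value for the $180^\circ$ wall. They also showed that entropies, the usual tool for proving that one-dimensional profiles are optimal \cite{JK,IMo}, cannot give it in general. Sequences of bounded energy are precompact in $L^1$, because \eqref{bloch} dominates the Aviles--Giga energy \cite{ADM,DKMO}.

\begin{definition}
A \emph{flat wall} is a field equal to $m^\pm\in S^1\times\{0\}$ on $\{\pm x\cdot n>0\}$, where $n\in S^1$ and $m^+-m^-$ is a nonzero multiple of $n$. Let $Q_n$ be the open unit square centered at $0$ with a side normal to $n$. As in \cite{P1}, let $E_{abst}(m^+,m^-,n)$ be the value of $\underline I(\,\cdot\,;Q_n)$ at the flat wall, and let
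\[
E_{per}(m^+,m^-,n):=\inf\frac1P\int_{\{0<x\cdot n^\perp<P\}}F(\nabla m,m)\,dx .
\]
The infimum is over $P>0$ and over $m\in\B(\R^2)\cap H^1_{loc}$ which are $P$-periodic in the direction $n^\perp$ and equal $m^\pm$ when $\pm x\cdot n$ is large. Restricting to functions of $x\cdot n$ defines $E_1(m^+,m^-,n)$.
\end{definition}

By rescaling, $E_{abst}\le E_{per}\le E_1\le C|m^+-m^-|^2$. The function $E_{abst}$ is lower semicontinuous, because $\underline I$ is.

\begin{definition}
An \emph{eikonal field} is a field $m\in\B(\Om)$ with $m_3=0$. We identify it with $m'$. Let $\A(\Om)$ be the set of eikonal fields of class $B^{1/2}_{2,\infty,loc}$, that is,
\[
\limsup_{h\to0}\frac1{|h|}\int_U|m(x+h)-m(x)|^2dx<\infty\qquad\text{for every }U\subset\subset\Om .
\]
With $J_m$ the approximate jump set, define
\[
K_{per}(m;\Om):=\begin{cases}\int_{J_m}E_{per}(m^+,m^-,n)\,d\Ha&\text{if }m\in\A(\Om),\\+\infty&\text{otherwise.}\end{cases}
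\]
\end{definition}

Every eikonal field of class $BV$ belongs to $\A$. We call a bounded open set strictly star-shaped if, after a translation, $\overline\Om\subset t\Om$ for every $t>1$. Bounded convex domains have this property.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] For every flat wall, $E_{abst}=E_{per}\ge c|m^+-m^-|^2$.
\item[(ii)] For every bounded open set $\Om$ we have $\underline I(\,\cdot\,;\Om)\ge K_{per}(\,\cdot\,;\Om)$.
\item[(iii)] If $\Om$ is strictly star-shaped, then $I_\e(\,\cdot\,;\Om)$ $\Gamma$-converges to $K_{per}(\,\cdot\,;\Om)$ on the whole of $L^1(\Om;\R^3)$. For any bounded open $\Om$, the $\Gamma$-limit equals $K_{per}$ at every $m$ which extends to a field in $\A(\Om')$, $\Om\subset\subset\Om'$, with $\Ha(J_m\cap\partial\Om)=0$.
\end{enumerate}
\end{theorem}

In this class of energies $E_{per}$ can be strictly smaller than $E_1$ (Remark \ref{twod}). Our second result says that this does not happen for weak walls of \eqref{bloch}.

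\begin{theorem}\label{weak}
There is $t_0>0$ such that, for the energy \eqref{bloch},
\[
E_{abst}=E_{per}=E_1=|m^+-m^-|^2\qquad\text{whenever }|m^+-m^-|\le t_0 .
\]
Hence, on a strictly star-shaped domain, the $\Gamma$-limit equals \eqref{conj} at every $m\in\A(\Om)$ whose jumps do not exceed $t_0$.
\end{theorem}

\begin{remark}
The conjecture of Ignat and Merlet is not settled here in full. For \eqref{bloch}, Theorem \ref{main} shows that the $\Gamma$-limit exists and has the form $\int_{J_m}\sigma(|m^+-m^-|)\,d\Ha$ with $ct^2\le\sigma(t)\le t^2$. We have $\sigma(t)=t^2$ for $t\le t_0$, and for $t=2$ by \cite{IM}. We do not determine $\sigma$ on $(t_0,2)$. We also treat only the exact constraint, and not its penalized version.
\end{remark}

As in \cite{CDL,P0,P1}, the recovery sequence is a mollification modified near the jump set. Two new facts are needed. First, for every limit of finite energy, the energy of the mollification is controlled by the quadratic jump measure alone. We derive this from the interaction functional of Ghiraldin and Lamy \cite{GL} (see also \cite{GP}), used with the Hilbert kernel. Second, two fields can be joined while keeping $|\nabla u|\le1$ exactly. We use maxima and minima in place of cut-off functions.

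For Theorem \ref{weak} we regard each line across the wall as a meridian of a sphere and apply the sharp Poincar\'e inequality there. The center of the line is chosen by a balancing condition in the spirit of Hersch \cite{He}. A moving center is used in a related way for viscous shocks in \cite{KV}.

Notation and the quoted results on the eikonal equation are collected in the Appendix.

\section{Preliminary results}

We identify $\R^2$ with $\mathbb C$ and write unit vectors as $e^{i\theta}$.

\begin{definition}
An \emph{entropy} is an absolutely continuous $2\pi$-periodic map $\Phi:\R\to\R^2$ such that $\Phi'(\theta)$ is a real multiple of $e^{i\theta}$. For $m=e^{i\theta}$ we write $\Phi(m)=\Phi(\theta)$. A locally integrable $\pi$-periodic function $\psi$ generates the entropy
\[
\Phi_\psi(\theta):=\frac12\int_{\theta-\pi}^\theta\psi(s)e^{is}\,ds,\qquad\Phi_\psi'(\theta)=\psi(\theta)e^{i\theta}.
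\]
\end{definition}

The map $\psi\mapsto\Phi_\psi$ is continuous from $L^1$ to $C^0$. By mollification, a bound on $\Div\Phi_\psi(m)$ in terms of the $L^\infty$, Lipschitz or $BMO$ norm of $\psi$ therefore needs to be proved only for smooth $\psi$.

For a flat wall we can write $m^\pm=e^{i(\bar\theta\pm\vartheta)}$ with $|\vartheta|\le\pi/2$ and $n=\pm ie^{i\bar\theta}$. Then
\begin{equation}\label{jump}
\big|(\Phi_\psi(m^+)-\Phi_\psi(m^-))\cdot n\big|=\Big|\int_{-\vartheta}^{\vartheta}\psi(\bar\theta+t)\sin t\,dt\Big| .
\end{equation}

Fix $\varrho\in C_c^\infty(B_1)$ with $\int\varrho^2=1$, and put $\varrho_\e=\e^{-1}\varrho(\cdot/\e)$. For an eikonal field $m$ define, at distance more than $\e$ from the boundary,
\begin{gather*}
\bar m_\e':=\varrho_\e^2*m,\qquad\bar m_\e:=\Big(\bar m_\e',\sqrt{1-|\bar m'_\e|^2}\Big),\\
\omega_\e(x)^2:=\e^{-4}\int_{B_\e(x)}\int_{B_\e(x)}|m(y)-m(z)|^2\,dy\,dz .
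\end{gather*}
The third component of $\bar m_\e(x)$ is the norm in $L^2(dy\,dz)$ of the function $2^{-1/2}\varrho_\e(x-y)\varrho_\e(x-z)(m(y)-m(z))$. Hence $\bar m_\e$ is a locally Lipschitz field in $\B$, and
\begin{equation}\label{moll}
|\bar m_{\e,3}|+\e|\nabla\bar m_\e|\le C\omega_\e .
\end{equation}

\begin{lemma}\label{entropy}
\begin{enumerate}
\item[(a)] Let $\e_j\to0$, let $m_j\in\B(\Om)\cap H^1_{loc}$ converge to $m$ in $L^1_{loc}$, and suppose that the energy densities converge weakly to a Radon measure $\mu$. Then $m$ is an eikonal field and $|\Div\Phi_\psi(m)|\le C\|\psi\|_\infty\,\mu$.
\item[(b)] Let $m$ be an eikonal field, and suppose that $\omega_\e^3/\e$ converges weakly to a Radon measure $\nu$ along a sequence $\e\to0$. Then $|\Div\Phi(m)|\le C\|\Phi\|_{C^2}\,\nu$ for every smooth entropy.
\end{enumerate}
\end{lemma}

\begin{proof}
These are standard computations \cite{DKMO,IM,DI}. If $re^{i\theta}$ is a bounded curl-free field of class $H^1$, then $re^{i\theta}\cdot\nabla\theta=ie^{i\theta}\cdot\nabla r$ where $r>0$. Thus
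\[
\Div\big(r^4\Phi(\theta)\big)=\Xi\cdot\nabla r^2,\qquad\Xi:=r^2\big(2\Phi(\theta)+\tfrac i2\Phi'(\theta)\big).
\]
For (a) apply this to $m_j'$, and use $|\nabla r^2|\le\e_j|\nabla m_j|^2+m_{j,3}^2/\e_j$. For (b) apply it to $\bar m_\e'$, and write the right-hand side as $\Div((r^2-1)\Xi)+(1-r^2)\Div\Xi$. The first term tends to $0$ in distributions. Since $\Xi$ is a Lipschitz function of $re^{i\theta}$, the second is bounded by $C\|\Phi\|_{C^2}\omega_\e^3/\e$, by \eqref{moll}.
\end{proof}

For $\gamma\in[2,3]$ consider the odd $\pi$-periodic kernel $\varphi(s)=|\sin s|^{\gamma-2}\cot s$. Let $\mathcal P_\gamma$ be the family of functions
\[
\psi_{\theta',\xi}(s):=\frac12\,\mathrm{p.v.}\!\int_{\theta'-\pi}^{\theta'}\varphi(s-t)\,\xi\cdot e^{it}\,dt,\q\qquad\theta'\in\R,\ \xi\in S^1 .
\]
The family $\mathcal P_3$ is bounded in the Lipschitz norm, since the kernel has bounded variation. The family $\mathcal P_{5/2}$ is bounded in $L^\infty$, since the kernel is integrable. The family $\mathcal P_2$ is bounded in $BMO$, since it consists of periodic Hilbert transforms of uniformly bounded functions.

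The argument for the next proposition is that of \cite{GL}, where $\gamma=3$.

\begin{proposition}\label{inter}
Let $\gamma\in[2,3]$, let $m$ be an eikonal field in $\Om$, and let $\mu$ be a Radon measure with $|\Div\Phi_\psi(m)|\le\mu$ for all $\psi\in\mathcal P_\gamma$. For $0\le\zeta\in C_c^1(\Om)$ and $0<|h|<\operatorname{dist}(\operatorname{supp}\zeta,\partial\Om)$,
\begin{equation}\label{besov}
\frac1{|h|}\int\zeta\,|m(\cdot+h)-m|^\gamma\le C\sup_{|z|\le|h|}\int\zeta(\cdot-z)\,d\mu+r(h).
\end{equation}
Here $C$ is universal, $r(h)\le C\|\nabla\zeta\|_{L^1}$, and $r(h)\to0$ as $h\to0$.
\end{proposition}

\begin{proof}
Define the continuous matrix function
\[
Z(\theta,\theta'):=\frac14\int_{\theta-\pi}^\theta\mathrm{p.v.}\!\int_{\theta'-\pi}^{\theta'}\varphi(s-t)\,e^{is}\otimes e^{it}\,dt\,ds .
\]
Then $Z(\theta,\theta')\xi=\Phi_{\psi_{\theta',\xi}}(\theta)$ and $Z(\theta',\theta)=-Z(\theta,\theta')^T$. For $\gamma=2$ the second identity follows by truncating the kernel.

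The entry combination $Z_{12}-Z_{21}$ is an even function $A$ of $\theta-\theta'$, and $A''(s)=\varphi(s)\sin s$. Therefore
\[
A'(s)=\frac{|\sin s|^{\gamma-2}\sin s}{\gamma-1},\qquad A(s)-A(0)\ge c\,|e^{is}-1|^\gamma .
\]
Moreover $Z(\theta,\theta)$ is antisymmetric, so it is a constant matrix $Z_0$.

Write $m=e^{i\theta}$, and let $Z^\delta(x,x')$ be the mollification of $Z(\theta(x),\theta(x'))$ in both variables. Use positively oriented orthonormal coordinates in which $h=|h|e_1$. By hypothesis and by the symmetry of $Z$, the functions
\[
f:=\sum_j\partial_{x_j}Z^\delta_{j2},\qquad f':=\sum_j\partial_{x_j'}Z^\delta_{2j}
\]
are bounded by the mollification of $\mu$, evaluated at $x$ and at $x'$ respectively. With $D_j=\partial_{x_j}+\partial_{x_j'}$ we have the identity
\[
\partial_{x_1'}\big(Z^\delta_{12}-Z^\delta_{21}\big)=D_1Z^\delta_{12}+D_2Z^\delta_{22}-f-f' .
\]
Put $x'=x+te_1$, multiply by $\zeta(x)$, and integrate over $x$ and over $0<t<|h|$. Then integrate the $D_j$ by parts and let $\delta\to0$. This gives \eqref{besov} with
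\[
r(h)=C\sup_{|z|\le|h|}\int|\nabla\zeta(x)|\,\big|Z(\theta(x),\theta(x+z))-Z_0\big|\,dx .
\]
This quantity tends to $0$ by the continuity of translations.
\end{proof}

Lamy and Marconi \cite{LM} proved that, for a large class of entropies, the production concentrates on the jump set when $m\in B^{1/\gamma}_{\gamma,\infty}$ with $\gamma<3$. We include a proof of the statement which we need.

\begin{proposition}\label{conc}
Let $m$ be an eikonal field such that $\int_U|m(\cdot+h)-m|^{5/2}=O(|h|)$ for every $U\subset\subset\Om$. Then $J_m$ is countably rectifiable, and for every smooth entropy
\begin{equation}\label{chain}
\Div\Phi(m)=\big(\Phi(m^+)-\Phi(m^-)\big)\cdot n\;\Ha\llcorner J_m .
\end{equation}
\end{proposition}

\begin{proof}
By Jensen's inequality, $\int_U\omega_\e^{5/2}\le C_U\e$ for small $\e$. Since $\omega_\e$ is bounded, there is a measure $\nu$ as in Lemma \ref{entropy}(b). The set
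\[
\Sigma:=\Big\{x:\ \limsup_{r\to0}\nu(B_r(x))/r>0\Big\}
\]
is $\sigma$-finite for $\Ha$. By Theorem \ref{DO} it suffices to show that $\nu(K)=0$ for every compact $K\subset\Om\setminus\Sigma$. Below, $U$ is an open neighborhood of $K$ inside a fixed compact subset of $\Om$, and $C$ does not depend on $U$.

Fix a small $\delta>0$, and then $R$ much larger than $1/\delta$. We claim that there is $L$ with the following property. If $B_{L\e}(x)\subset\Om$ and
\begin{equation}\label{light}
\nu(B_{L\e}(x))\le\e/L,\qquad\omega_\e(x)\ge\delta,
\end{equation}
then
\begin{equation}\label{vortex}
\big|\{\omega_\e\ge\delta\}\cap B_{2R\e}(x)\big|\le C\e^2/\delta^2,\qquad\omega_{2R\e}\ge c\ \text{ on }B_{R\e}(x).
\end{equation}
Suppose not, and consider the fields $m(x+\e\,\cdot)$ along counterexamples with $L\to\infty$. By Lemma \ref{entropy}(b) and Proposition \ref{inter} with $\gamma=3$, they are precompact in $L^1_{loc}(\R^2)$. A limit has no entropy production, and it is not constant because $\omega_1(0)\ge\delta$. By Theorem \ref{JOP} it equals $\pm(y-y_0)/|y-y_0|$. For this field $\omega_1(y)\le C/|y-y_0|$, so $|y_0|\le C/\delta\le R/2$. Thus $|\{\omega_1\ge\delta/2\}|\le C/\delta^2$, and $\omega_{2R}\ge2c$ on $B_R$. Along the sequence, $\omega_1$ and $\omega_{2R}$ converge locally uniformly. This is a contradiction, and the claim follows.

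We split $\e^{-1}\int_U\omega_\e^3$ into three parts. The set where $\omega_\e<\delta$ contributes at most $C\delta^{1/2}$.

Among the points of $U$ satisfying \eqref{light}, choose a maximal $2R\e$-separated subset. The second part of \eqref{vortex} and the bound $\int\omega_{2R\e}^{5/2}\le CR\e$ show that it has at most $C/(R\e)$ elements. By the first part of \eqref{vortex}, the points satisfying \eqref{light} contribute at most $C/(R\delta^2)$.

The remaining points lie in $H_\e=\{x\in U:\nu(B_{L\e}(x))>\e/L\}$. By Fubini's theorem,
\[
\frac{|H_\e|}\e\le\pi L^3\,\nu\big(\{z:\ \operatorname{dist}(z,U)<L\e,\ \nu(B_{2L\e}(z))>\e/L\}\big).
\]
The upper limit of the right-hand side is at most $\pi L^3\nu(\Sigma\cap\overline U)$. Altogether,
\[
\nu(K)\le C\delta^{1/2}+\frac C{R\delta^2}+CL^3\nu(\Sigma\cap\overline U).
\]
Let $\overline U$ shrink to $K$, then let $R\to\infty$, and finally let $\delta\to0$.
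\end{proof}

\section{The lower bound}

We write $\lambda_m:=|m^+-m^-|^2\,\Ha\llcorner J_m$.

\begin{theorem}\label{lower}
We have $E_{abst}\ge c|m^+-m^-|^2$. In the situation of Lemma \ref{entropy}(a), $J_m$ is countably rectifiable,
\begin{equation}\label{lb}
\mu\ge E_{abst}(m^+,m^-,n)\,\Ha\llcorner J_m,
\end{equation}
and for every $0\le\zeta\in C^1_c(\Om)$
\begin{equation}\label{sharp}
\limsup_{h\to0}\frac1{|h|}\int\zeta\,|m(\cdot+h)-m|^2\le C\int\zeta\,d\lambda_m<\infty .
\end{equation}
In particular $m\in\A(\Om)$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{entropy}(a) to a sequence converging to a flat wall, with $\psi(\bar\theta+t)=\sgn\sin2t$. By \eqref{jump},
\[
E_{abst}\ge c(1-\cos\vartheta)\ge c'|m^+-m^-|^2 .
\]

Now let $m$ and $\mu$ be general. By Lemma \ref{entropy}(a) and Proposition \ref{inter} with $\gamma=5/2$, the hypothesis of Proposition \ref{conc} holds. So $J_m$ is rectifiable and \eqref{chain} is valid.

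Inequality \eqref{lb} is the blow-up argument of \cite{P2}. For $\Ha$-a.e.\ $z\in J_m$, the density of $\mu$ with respect to $\Ha\llcorner J_m$ is $\lim_{r\to0}\mu(z+r\overline Q_n)/r$. By scaling, each quotient is at least $\underline I(m(z+r\,\cdot);Q_n)$. The fields $m(z+r\,\cdot)$ converge to a flat wall, and $\underline I$ is lower semicontinuous.

It follows that $\lambda_m\le C\mu$. In \eqref{jump} we may subtract from $\psi$ its mean over the interval of integration. Hence \eqref{chain} gives
\[
|\Div\Phi_\psi(m)|\le C\|\psi\|_{BMO}\,\lambda_m .
\]
A second application of Proposition \ref{inter}, now with $\gamma=2$ and the measure $C\lambda_m$, proves \eqref{sharp}.
\end{proof}

\section{Construction of the upper bound}

\subsection{The mollified sequence}

\begin{corollary}\label{primary}
Let $m\in\A(\Om)$. Then $J_m$ is countably rectifiable, $\lambda_m$ is locally finite, and
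\[
\limsup_{\e\to0}I_\e(\bar m_\e;K)\le C\lambda_m(K)\qquad\text{for every compact }K\subset\Om .
\]
\end{corollary}

\begin{proof}
Let $0\le\zeta\in C_c^1(\Om)$ equal $1$ near $K$. By \eqref{growth} and \eqref{moll}, for small $\e$,
\[
I_\e(\bar m_\e;K)\le\frac C\e\int_K\omega_\e^2\le C\sup_{0<|h|\le2\e}\frac1{|h|}\int\zeta\,|m(\cdot+h)-m|^2 .
\]
So $\bar m_\e$ has locally bounded energy, and Theorem \ref{lower} applies to $m$. Use \eqref{sharp} and let $\zeta$ decrease to $\one_K$.
\end{proof}

\subsection{Modification near a single flat wall}

Rotations of the plane and the change $u\mapsto-u$ preserve our hypotheses on $F$. In coordinates $(x,y)$ we may therefore take the flat wall to be
\[
m_\theta=(\nabla u_\theta,0),\qquad u_\theta(x,y)=|x|\sin\theta+y\cos\theta,\qquad0<\theta<\pi .
\]
Replacing $m_3$ by $|m_3|$ does not change the energy. So in this section all fields have $m_3\ge0$, and each is determined by its potential.

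For $0<\eta<\frac12\sin\theta$ put
\[
\Pi(x,y):=\min\big\{u_{\theta-\eta}(x,y+1)-\cos\theta,\ u_{\theta+\eta}(x,y-1)+\cos\theta\big\}.
\]
This function is piecewise affine, and $|\nabla\Pi|=1$. With $\theta_\pm=\theta\pm\eta/2$,
\[
\Pi-u_\theta=2\sin\tfrac\eta2\,\min\big\{(1+y)\sin\theta_--|x|\cos\theta_-,\ (1-y)\sin\theta_++|x|\cos\theta_+\big\}.
\]
Thus $|\nabla(\Pi-u_\theta)|\le\eta$, and
\[
D:=\{\Pi\ge u_\theta\}=\{-1+|x|\cot\theta_-\le y\le1+|x|\cot\theta_+\}.
\]
This set consists of two triangles of height at most $2/\eta$ over the base $\{0\}\times[-1,1]$. Its translates by $(0,2j)$, $j\in\mathbb Z$, have disjoint interiors.

The collar $D_\rho:=\{0\le\Pi-u_\theta\le\rho\}$ has area at most $C_\theta\rho/\eta^2$. It meets the axis $\{x=0\}$ and the other jump lines of $\nabla\Pi$ in a total length of at most $C_{\theta,\eta}\rho$. The constants $C_\theta$, here and below, are uniform when $\sin\theta$ is bounded away from $0$. Fix an open ball $B\supset D$.

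\begin{lemma}\label{insert}
For every small $\rho>0$ there is $\delta>0$ with the following property. Let $\e<\delta$, and let $m^1,m^2\in\B(B)\cap H^1$ satisfy $\|m^i-m_\theta\|_{L^1(B)}<\delta$. Then there is $m\in\B(B)\cap H^1$ whose potential equals that of $m^2$ outside a compact subset of the interior of $D$, such that
\[
I_\e(m;D)\le I_\e(m^1;D)+C_\theta\eta+C_{\theta,\eta}\big(\rho+I_\e(m^1;D_\rho)+I_\e(m^2;D_\rho)\big).
\]
\end{lemma}

\begin{proof}
Write $m^i=(\nabla u^i,v^i)$. Let $m^0=(\nabla u^0,v^0)$ be the mollification of $(\nabla\Pi,0)$ at scale $\e$. By \eqref{moll}, $I_\e(m^0;D_\rho)\le C_{\theta,\eta}\rho$ for $\e<\rho$.

Put $\ell=\eta\e$. If $\delta$ is small, then $\ell\le\rho/100$, and we can choose the additive constants so that on $D$
\[
|u^0-\Pi|+|u^1-u_\theta|+|u^2-u_\theta|\le\rho/100 .
\]
Let $\vartheta(t)=\frac\pi4(1+t)$ on $[-1,1]$, extended by constants. Define $M$ by $M'=\sin^2\vartheta$ and $M(t)=\max(t,0)$ for $|t|\ge1$. For $c_2\in[\rho/5,2\rho/5]$ and $c_1\in[3\rho/5,4\rho/5]$ set, in $D$,
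\[
u:=u^0-c_2+\ell M\Big(\frac{u^2+c_2-u^0}\ell\Big)-\ell M\Big(\frac{u^0-u^1-c_1}\ell\Big).
\]
The two layers $\{|u^0-u^i-c_i|\le\ell\}\cap D$ are disjoint and lie in $D_\rho$. Outside them, $\nabla u$ equals one of $\nabla u^0,\nabla u^1,\nabla u^2$. We have $\nabla u=\nabla u^1$ in $D\setminus D_\rho$, and $u=u^2$ near $\partial D$. Extend $u$ by $u^2$.

In the $i$-th layer put $d=\nabla u^0-\nabla u^i$ and $\phi=\vartheta(\pm(u^0-u^i-c_i)/\ell)$, with the plus sign for $i=1$. Then $\nabla u=\sin^2\phi\,\nabla u^i+\cos^2\phi\,\nabla u^0$, and
\[
v:=\sqrt{1-|\nabla u|^2}=\big|\big(v^i\sin\phi,\ v^0\cos\phi,\ d\sin\phi\cos\phi\big)\big| .
\]
So $m=(\nabla u,v)\in\B(B)\cap H^1$. Let $e^j$ denote the energy density of $m^j$. Since $|\nabla\phi|\le|d|/\ell$, the energy density of $m$ in the layer is at most
\[
\frac C{\eta^2}(e^0+e^i)+\frac C\e\Big(|d|^2+\frac{|d|^4}{\eta^2}\Big).
\]
A given point lies in the layer for a fraction at most $10\ell/\rho$ of the admissible $c_i$. Hence, for some $c_i$, the integral of the last term over the layer is at most
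\[
\frac C\rho\int_{D_\rho}\Big(\eta|d|^2+\frac{|d|^4}\eta\Big).
\]
As $\delta\to0$ we have $d\to\nabla(\Pi-u_\theta)$ in $L^4$. For small $\delta$ this expression is therefore at most $C\eta^3|D_\rho|/\rho+\eta\le C_\theta\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
Take a sequence which realizes $E_{abst}$. By \eqref{lb}, every weak limit of its energy densities in the square is at least $E_{abst}\Ha\llcorner\{x=0\}$. Comparing total masses, we see that equality holds. After a dilation the sequence is defined on a square containing $\overline B$.

Apply Lemma \ref{insert} with $m^1$ a term of this sequence and with $m^2$ the mollification of $m_\theta$. Choose $\rho$ small, and then a term with $\e$ small. We obtain
\[
I_\e(m;D)\le2E_{abst}+C_\theta\eta .
\]
Make the same modification of $m^2$ in every translate $D+(0,2j)$. The resulting field is $2$-periodic in $y$ and equals $m_\theta$ for large $|x|$. Outside the translates its energy per period is $O(\e)$, because the density of $m^2$ is at most $C/\e$ and is supported in $\{|x|\le\e\}$.

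Dilating by $1/\e$ gives $E_{per}\le E_{abst}+C_\theta\eta+O(\e)$. Thus $E_{per}=E_{abst}$. The rest of (i), and (ii), follow from Theorem \ref{lower}.
\end{proof}

\begin{remark}\label{twod}
Replace $u_\theta$ by $\Pi$ in $D$, and repeat this periodically. The mollified field avoids a fixed neighborhood of the points $(0,\cos\theta,\pm\sin\theta)$, except on an area $O(\e^2)$ per period. On the other hand, every one-dimensional profile passes through one of these points. So if the potential $m_3^2$ is multiplied by a large factor near them, $E_{per}$ stays bounded while $E_1$ becomes arbitrarily large.
\end{remark}

\subsection{The approximating sequence for a general limit}

\begin{proposition}\label{upper}
If $\Om\subset\subset\Om'$ and $m\in\A(\Om')$, then
\[
\overline I(m;\Om)\le\int_{J_m\cap\overline\Om}E_{per}(m^+,m^-,n)\,d\Ha .
\]
\end{proposition}

\begin{proof}
Fix $\Om\subset\subset U\subset\subset\Om'$ and $a_0>0$. By Corollary \ref{primary}, the set $J^0=\{z\in J_m\cap U:|m^+-m^-|\ge2a_0\}$ has finite length. Fix $0<\eta<a_0/2$. The constants $C_0$ below depend on $a_0$ and $\Ha(J^0)$, but not on $\eta$.

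At $\Ha$-a.e.\ $z\in J^0$, the blow-ups of $m$ converge to a flat wall. At the same points, the blow-ups of the measures $\lambda_m$, $E_{per}\Ha\llcorner J_m$ and $\Ha\llcorner J^0$ converge to the corresponding multiples of length on its jump line.

At such a point, take $D$ and $D_\rho$ in the coordinates adapted to the wall. Apply Lemma \ref{insert} with parameter $\e/r$ and $m^2=\bar m_\e(z+r\,\cdot)$. For $m^1$ take a periodic profile of cost at most $E_{per}+\eta$, contracted by the factor $\e/r$. By Corollary \ref{primary},
\[
\limsup_{r\to0}\,\limsup_{\e\to0}I_{\e/r}(m^2;D_\rho)\le C\limsup_{r\to0}\frac{\lambda_m(z+rD_\rho)}r\le C_{\theta,\eta}\rho .
\]
The same bound holds for $m^1$. Choose $\rho$ small. Then, for all small $r$, we can modify $\bar m_\e$ inside $D_{z,r}:=z+rD$ so that the new field $m_\e$ satisfies
\begin{equation}\label{local}
\limsup_{\e\to0}I_\e(m_\e;D_{z,r})\le\int_{J_m\cap D_{z,r}}E_{per}\,d\Ha+C_0\eta r .
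\end{equation}
For small $r$ we also have $D_{z,r}\subset U$, $|D_{z,r}|\le\eta r$ and $\Ha(J^0\cap D_{z,r})\ge r$. We discard the countably many $r$ for which $\lambda_m(\partial D_{z,r})>0$.

The closed set $D_{z,r}$ lies in a ball $B_{Rr}(z)$ with $R=R(a_0,\eta)$, and for small $r$ it carries a fixed fraction of the length of $J^0$ in that ball. By the Vitali--Besicovitch theorem, finitely many disjoint sets $D_{z,r}$ therefore cover a fixed fraction of $J^0$. We repeat the selection in the open complement. After finitely many rounds we have disjoint sets $D_{z_i,r_i}$ which cover $J^0$ up to length $\eta$, and $\sum r_i\le\Ha(J^0)$.

Modify $\bar m_\e$ in all these sets. Then $\limsup\|m_\e-m\|_{L^1(\Om)}\le C_0\eta$. Use \eqref{local} in each set, and Corollary \ref{primary} on the part of $\overline\Om$ outside their interiors. This gives
\[
\limsup_{\e\to0}I_\e(m_\e;\Om)\le\int_{J_m\cap U}E_{per}\,d\Ha+C\lambda_m(U\setminus J^0)+C_0\eta .
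\]
Let $\eta\to0$, then $a_0\to0$, and finally let $U$ shrink to $\overline\Om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
The second assertion follows from Proposition \ref{upper} and (ii). For the first, let $m\in\A(\Om)$ and $t>1$. Then $m(\cdot/t)\in\A(t\Om)$, and Proposition \ref{upper} gives $\overline I(m(\cdot/t);\Om)\le tK_{per}(m;\Om)$. Let $t\to1$ and use the lower semicontinuity of $\overline I$.
\end{proof}

\section{Application to weak Bloch walls}

We now prove Theorem \ref{weak}. By the symmetries of \eqref{bloch} we may take $n=e_1$ and $m^\pm=(\pm a,b,0)$, where $a>0$ is small and $b=\sqrt{1-a^2}$. The profile $(a\tanh x,\,b,\,a/\cosh x)$ has energy $4a^2$. Cutting off its tails along the same semicircle gives $E_1\le4a^2$. By Theorem \ref{main}(i) it remains to prove $E_{per}\ge4a^2$.

Let $m=(p,q,v)$ be a competitor for $E_{per}$. Thus $m$ is periodic in $y$, equals $m^\pm$ for large $\pm x$, and satisfies
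\[
p^2+q^2+v^2=1,\qquad p_y=q_x .
\]
Put $e=|\nabla m|^2+v^2$ and $E(y)=\int e\,dx$. We shall construct a periodic, absolutely continuous function $\mathcal G^*(y)$ such that
\begin{equation}\label{goal}
E(y)\ge4a^2+\frac{d}{dy}\mathcal G^*(y)\qquad\text{for a.e.\ }y .
\end{equation}
Integration over a period then proves the theorem.

In this section integrals are over $x\in\R$ at fixed $y$. The constants $c,C$ are universal unless we say otherwise.

\subsection{The energy of a single line}

Given a center $X\in\R$, put
\[
T=\tanh(x-X),\qquad w=T_x=1-T^2,\qquad\av f=\frac12\int wf\,dx .
\]
The bracket is a probability average, and
\begin{equation}\label{osc}
|f(x)-\av f|\le C(1+|x-X|)^{1/2}\|f_x\|_{L^2}.
\end{equation}
Decompose
\[
p=\bar p+\alpha T+\tilde p,\qquad v=\beta\sqrt w+\tilde v,
\]
where $\bar p=\av p$, $\alpha=3\av{Tp}$ and $\beta=\frac32\av{\sqrt w\,v}$. We also use
\[
d=|m-(0,1,0)|=\sqrt{2(1-q)},\qquad N=\av{d^2}^{1/2},\qquad Y=\beta^2-\alpha^2 .
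\]
Then $0<N\le2$ and $|\bar p|+|\alpha|+|\beta|\le CN$. Define
\begin{gather*}
Q:=\int p_x^2-2w(p-\bar p)^2,\qquad V:=\int(v_x+Tv)^2=\int v_x^2+v^2-2wv^2,\\
S:=Q+V+\int q_x^2+|m_y|^2 .
\end{gather*}
By construction,
\begin{equation}\label{slice}
E=S+4\av{1-q^2}-4\bar p^2 .
\end{equation}

In the variable $T$, the forms $\int f_x^2\,dx$ and $\int wf^2\,dx$ are those of Legendre's operator, whose eigenvalues are $0,2,6,\dots$. Therefore $Q\ge\frac23\int\tilde p_x^2\ge4\int w\tilde p^2$. The operator $-\partial_x^2+1-2w$ is nonnegative, its kernel is spanned by $\sqrt w$, and its essential spectrum is $[1,\infty)$. Therefore $\|\tilde v\|_{H^1}^2\le CV$. Thus $S$ controls $\tilde p$ and $\tilde v$, and
\begin{equation}\label{dens}
e\le C(\alpha^2+\beta^2)w+\tilde e,\qquad\text{where }\tilde e\ge0,\quad\int\tilde e\le CS .
\end{equation}

The next lemma controls $Y$, which vanishes on every one-dimensional optimal profile centered at $X$.

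\begin{lemma}\label{virial}
Let $P=5T^3-3T$, $A=\av{Pp}$, $\Delta=\av{Pq_x}$ and $\mathcal M=A\Delta/N$. Then $\mathcal M$ is a bounded function of $(X,y)$, and
\[
\partial_y\mathcal M\ge c\,\frac{Y^2}N-CS,\qquad|\partial_X\mathcal M|\le C\min\Big\{N\sqrt S,\ \frac SN\Big\}.
\]
\end{lemma}

\begin{proof}
The polynomial $P$ is odd and orthogonal to $T$. Hence $A=\av{P\tilde p}$ and $\partial_XA=\av{P\tilde p_x}$, and both are $O(\sqrt S)$. Integration by parts gives $\Delta=\frac14\int(wP)_x\,d^2$. The two formulas for $\Delta$ show that
\[
|\Delta|+|\partial_X\Delta|\le C\min\{N^2,\sqrt S\}.
\]
Also $|\partial_XN|\le CN$. This proves the boundedness and the estimate for $\partial_X\mathcal M$.

Next, $\partial_yA=\Delta$ and $|\partial_y\Delta|+|\partial_y(N^2)|\le CN\sqrt S$. Hence $\partial_y\mathcal M\ge\Delta^2/N-CS$.

Finally insert $d^2=p^2+v^2+(1-q)^2$ in the second formula for $\Delta$. The last term contributes $\av{P(1-q)q_x}=O(N\sqrt S)$. With an error of the same size, $p^2+v^2$ can be replaced by $\bar p^2+\alpha^2+2\bar p\alpha T+Yw$. The function $(wP)_x$ is even about $X$ and has integral zero, and $\frac14\int(wP)_xw=-\frac4{35}$. Therefore $\Delta=-\frac4{35}Y+O(N\sqrt S)$, which completes the proof.
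\end{proof}

\subsection{The nonlocal calibration}

Put $k=q-b$. Since $\int Tp_y=\int Tk_x=-2\av k$, identity \eqref{slice} becomes
\begin{equation}\label{basic}
E-4a^2-4b\int Tp_y=S-4\bar p^2-4\av{k^2}.
\end{equation}
This suggests maximizing a renormalized $\int Tp$ over $X$, which would give $\bar p=0$. To absorb $\av{k^2}$ as well, we replace $p$ by a nonlinear function $g(m)$.

Fix an odd function $G\in C_c^\infty(\R)$ such that $G(t)=t-t^3/3$ near $0$, $G\ge0$ on $[0,\infty)$, and $-\frac14\le G'(t)<1$ for $t\ne0$. Fix an even smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $[-1,1]$ and $\zeta=0$ outside $(-2,2)$. For a small $\tau>0$ let
\[
\rho_1=\tau^7,\qquad\rho_2=\tau,\qquad\delta_j=\rho_j^4,\qquad\lambda=\tfrac12(\delta_1^{-2}+\delta_2^{-2}).
\]
Define smooth functions on $S^2$ by
\[
g=\frac{\one_{\{q>0\}}}2\sum_{j=1}^2\delta_jG\Big(\frac p{\delta_j}\Big)\zeta\Big(\frac v{\rho_j}\Big),\qquad
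\gamma=\frac{\one_{\{q>0\}}}2\sum_{j=1}^2G'\Big(\frac p{\delta_j}\Big)\zeta\Big(\frac v{\rho_j}\Big),
\]
and $f=p-g$. Then $|f|,|g|\le|p|$ and $|g|\le C\delta_2$. Near $(0,1,0)$ we have $f=\lambda p^3/3$.

For a small $\kappa>0$ set
\[
\mathcal G(X,y):=4b\int\big[Tg(m)+\lambda a^2T^3p-g(m^+)-\lambda a^3\big]\,dx-\kappa\mathcal M,
\]
and $\mathcal G^*(y):=\max_X\mathcal G(X,y)$. The parameters are chosen in the order $\kappa$, $\tau$, $a$.

Since $g(m^+)+\lambda a^3>0$, we have $\mathcal G\to-\infty$ as $|X|\to\infty$, uniformly in $y$. So the maximizers stay in a bounded set. For such $X$, $\mathcal G$ is a $C^1$, uniformly Lipschitz function of $m(\cdot,y)$ in the $L^2$ norm. Thus $\mathcal G^*$ is periodic and absolutely continuous.

For a.e.\ $y$, both $\mathcal G^*$ and the $L^2$-valued map $y\mapsto m(\cdot,y)$ are differentiable. Fix such a $y$ and a maximizer $X$. The function $\mathcal G^*-\mathcal G(X,\cdot)$ is nonnegative and vanishes at $y$, so $\frac d{dy}\mathcal G^*=\partial_y\mathcal G(X,y)$. No regularity of $X$ as a function of $y$ is needed. Hence \eqref{goal} is the inequality $\mathcal R\ge0$, where
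\begin{equation}\label{R}
\mathcal R:=E-4a^2-4b\int Tg_y-4b\lambda a^2\int T^3q_x+\kappa\,\partial_y\mathcal M .
\end{equation}
The condition $\partial_X\mathcal G=0$ and Lemma \ref{virial} give the balancing relation
\begin{equation}\label{balance}
\big|\av g+3\lambda a^2\av{T^2p}\big|\le C\kappa\min\Big\{N\sqrt S,\ \frac SN\Big\}.
\end{equation}

\begin{proposition}\label{large}
For $\kappa$ small, and then $\tau$ small, there is $c_*>0$ such that for all small $a$
\[
\mathcal R\ge c_*\min\{1,\,S+N^4\}-C\lambda a^2 .
\]
\end{proposition}

\begin{proof}
All error terms will be bounded by
\[
\mathcal E:=\int\min(d,\tau)^2\,e+\frac1{|\log\tau|}\int_{\{d\ge\tau^6\}}e .
\]

\emph{Step 1: a flux for $g$.} Put
\[
H_j(p)=-\int_{|p|}^1G'\Big(\frac t{\delta_j}\Big)\frac{t\,dt}{\sqrt{1-t^2}},\qquad
H=\frac12\sum_{j=1}^2\Big[\one_{\{q>0\}}H_j(p)\zeta\Big(\frac v{\rho_j}\Big)-H_j(0)\Big].
\]
Then $|H_j|\le C\delta_j^2$ and $H(m^+)=H(m^-)\ge0$. Since $p_y=q_x=-(pp_x+vv_x)/q$, the expression $g_y+H_x+\gamma vv_x$ equals
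\[
\gamma\Big[pp_x\Big(\frac1{\sqrt{1-p^2}}-\frac1q\Big)+vv_x\Big(1-\frac1q\Big)\Big]
\]
plus terms containing $\zeta'$. The displayed term is $O(d^2|v||m_x|)$. The others are bounded by $C\rho_j^3|\nabla m|$ and are supported where $|v|\ge\rho_j$. All of them vanish unless $d\le C\tau$. Consequently
\begin{equation}\label{step1}
-4\int Tg_y\ge-8\av H+4\int T\gamma vv_x-C\mathcal E .
\end{equation}

\emph{Step 2: the terms in $v$.} Let $\chi=\chi(d)$ equal $1$ for $d\le\tau^6$, equal $\frac12$ for $d\ge\tau^5$, and be affine in $\log d$ in between. Put $W=2\gamma-\chi$.

If $d\le\tau^5$, then $\frac14\le\gamma\le1$. If $d\ge\tau^6$ or $|v|\ge2\tau^7$, the term $j=1$ in $\gamma$ vanishes, so $-\frac18\le\gamma\le\frac12$. It follows that $-\frac34\le W\le1$ everywhere, and that $W\le\frac12$ where $|v|\ge2\tau^7$.

Subtract $\int(T\chi v^2)_x=0$, and note that $\int v^2|\chi_x|\le C\mathcal E$. We obtain
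\begin{align}
\int v_x^2+v^2+4T\gamma vv_x&\ge\int(v_x+WTv)^2+(1-W^2)T^2v^2-C\mathcal E\notag\\
&\ge cV+c\int_{\{|v|\ge2\tau^7\}}T^2v^2-C\mathcal E .\label{step2}
\end{align}

\emph{Step 3: the terms in $p$.} By \eqref{balance},
\[
\bar p^2-\av f^2=\av g\big(\bar p+\av f\big)\le C\kappa S+C\lambda a^2 .
\]
With $\Psi:=2pg-g^2-2H$, this gives
\begin{equation}\label{step3}
\int p_x^2-8\av H\ge Q+4\av{(f-\av f)^2}+4\av\Psi-C\kappa S-C\lambda a^2 .
\end{equation}
Let $g_0(p)$ and $\Psi_0(p)$ be the values of $g$ and $\Psi$ at $(p,\sqrt{1-p^2},0)$. Then $\Psi_0$ is even, $\Psi_0(0)=0$, and
\[
\Psi_0'=2g_0(1-g_0')-2pg_0'\Big(\frac1{\sqrt{1-p^2}}-1\Big).
\]
For $p\ge0$ the first term is nonnegative. For $0\le p\le c\delta_2$ it is at least $cp\min(1,p^2/\delta_1^2)$. The primitive of the second term is $O(\min(p,\delta_2)^4)$. So, for small $\tau$,
\[
\Psi_0(p)\ge c\,\phi(|p|),\qquad\phi(t):=\min\{t^4/\delta_1^2,\ t^2,\ \delta_2^2\}.
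\]
Where $q\le0$ we have $\Psi=\Psi_0(1)\ge c\delta_2^2$. Where $q>0$ we have
\[
|\Psi-\Psi_0(p)|\le C\sum_j\delta_j^2\one_{\{|v|\ge\rho_j\}}\le C\min(d,\tau)^2v^2 .
\]

Now combine \eqref{step1}--\eqref{step3} with Lemma \ref{virial} and the inequality $E\ge bE$. If $\kappa$ is a sufficiently small universal constant, the result is
\begin{equation}\label{sum}
\mathcal R\ge c\kappa\Big(\mathcal T+\frac{Y^2}N\Big)-C\mathcal E-C\lambda a^2,
\end{equation}
where
\[
\mathcal T:=S+\av{(f-\av f)^2}+\av{\phi(|p|)}+\delta_2^2\av{\one_{\{q\le0\}}}+\int_{\{|v|\ge2\tau^7\}}T^2v^2 .
\]

\emph{Step 4: absorbing $\mathcal E$.} Put $B=|\bar p|+|\alpha|$. We claim that
\begin{equation}\label{amp}
\phi(B)\le C\mathcal T,\qquad\alpha^2+\beta^2\le C(\mathcal T+\tau^{14}).
\end{equation}
Either $S\ge cB^2$, or by \eqref{osc} $|p|\ge cB$ on one of the intervals $X\pm[1,2]$. This proves the first bound. Similarly, either $S\ge c\beta^2$ or $|v|\ge c|\beta|$ on $X+[1,2]$, which proves the bound for $\beta$. If $B\le\delta_2$, the first bound gives $B^2\le C\mathcal T+\delta_1^2$. If $B>\delta_2$, it gives $\delta_2^2\le C\mathcal T$, and we use $\alpha=3\av{T(f-\av f)}+O(\delta_2)$. This proves \eqref{amp}.

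Let $o(1)$ denote quantities which tend to $0$ with $\tau$, uniformly in $m$. By \eqref{dens},
\begin{equation}\label{err}
\mathcal E\le o(1)S+C(\alpha^2+\beta^2)\Big(\min(N,\tau)^2+\frac{\av{\one_{\{d\ge\tau^6\}}}}{|\log\tau|}\Big).
\end{equation}
If $\mathcal T\ge\tau^{14}$, then \eqref{amp} and \eqref{err} give $\mathcal E\le o(1)\mathcal T$, and the assertion follows from \eqref{sum}.

Suppose now that $\mathcal T<\tau^{14}$. By \eqref{amp}, $B+|\beta|\le C\tau^7$. Also $\av{\one_{\{q\le0\}}}\le\tau^6$. Since $d^2\le2(p^2+v^2)$ where $q>0$,
\[
N^2\le C(B^2+\beta^2+S)+4\av{\one_{\{q\le0\}}} .
\]
In particular $\av q\ge\frac12$. Chebyshev's inequality and \eqref{osc} then give $\av{\one_{\{q\le0\}}}\le CS$. Hence $N\le C\tau^7$, and
\begin{equation}\label{quartic}
N^4\le C(B^4+Y^2+S^2)\le C\tau^7\Big(\mathcal T+\frac{Y^2}N\Big).
\end{equation}
By \eqref{osc} and \eqref{dens}, $\av{d^{14}}\le C(N^2+S)^7$. Therefore
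\[
\av{\one_{\{d\ge\tau^6\}}}\le C\tau^{-84}(N^2+S)^7\le C(N^2+S).
\]
So \eqref{err} gives $\mathcal E\le o(1)S+CN^4$. The assertion follows from \eqref{sum} and \eqref{quartic}.
\end{proof}

\begin{proposition}\label{small}
For $\kappa$ small, and then $\tau$ small, there is $\eta>0$ such that $\mathcal R\ge0$ whenever $a\le\eta$ and $S+N^2\le\eta$.
\end{proposition}

\begin{proof}
Here $\kappa$ and $\tau$ are fixed, $o(\cdot)$ refers to $\eta\to0$, and the constants in $O(\cdot)$ may depend on $\tau$. Let $d_*=d_*(\tau)>0$ be such that $f=\lambda p^3/3$ for $d\le4d_*$.

We have $\sup_x|v|=o(1)$. Since $\av q=1-N^2/2$, estimate \eqref{osc} gives
\begin{equation}\label{tail}
\av{\one_{\{d\ge d_*\}}}=O\big(\av{(q-\av q)^4}\big)=O(S^2).
\end{equation}

First we estimate $\bar p=\av f+\av g$. By \eqref{tail} and parity,
\[
\av f=\tfrac\lambda3\av{p^3-\alpha^3T^3}+O(S^2)=o\big(|\bar p|+\sqrt S\big),\qquad\av{T^2p}=O\big(|\bar p|+\sqrt S\big).
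\]
Together with \eqref{balance} this yields $\bar p^2=o(S)$.

Next we replace $f$ by $\lambda p^3/3$. On the band $|v|<\tau^7$, which contains the values of $m(\cdot,y)$,
\[
(f-\lambda p^3/3)_y=\psi q_x,\qquad\psi:=1-\gamma-\lambda p^2 .
\]
Write $(p,q)=r(\sin t,\cos t)$. Then $\psi=\psi_0(t)+O(v^2)$, where $\psi_0$ is smooth, even, $2\pi$-periodic and vanishes near $0$. The function
\[
h:=-\int_0^t\psi_0(s)\sin s\,ds+(r-1)\psi_0(t)\cos t
\]
is single-valued on the band, and $\psi q_x-h_x=O(v^2|m_x|)$. Both $h$ and $\psi$ vanish for $d\le d_*$, in particular at $m^\pm$. By \eqref{dens} and \eqref{tail},
\[
\int T(f-\lambda p^3/3)_y=-2\av h+O\Big(\sup_x|v|\int_{\{d\ge d_*\}}e\Big)=o(S).
\]
So \eqref{basic} and \eqref{R} give
\begin{equation}\label{Rsmall}
\mathcal R=S-4\av{k^2}+4b\lambda\int T(p^2-a^2T^2)q_x+\kappa\,\partial_y\mathcal M+o(S).
\end{equation}

Put $\Theta=T^2v^2-wp^2=T^2(1-q^2)-p^2$. Then $p^2-a^2T^2=T^2(b^2-q^2)-\Theta$, and $(q^2-b^2)q_x=\frac13\big(k^2(q+2b)\big)_x$. Hence
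\[
\int T(p^2-a^2T^2)q_x=\int T^2w(q+2b)k^2-\int T\Theta q_x .
\]
For small $a$ we have $4b(q+2b)\ge1$. We also have
\[
4\av{k^2}\le\frac14\int k_x^2+\lambda\int T^2wk^2
\]
once $\lambda$ exceeds a universal constant, that is, once $\tau$ is small. To see this, use the bound
\[
\int_{|x-X|\le\rho}k^2\le C\rho^2\int k_x^2+C\int_{\rho\le|x-X|\le2\rho}k^2
\]
with a small fixed $\rho$.

Finally,
\[
\Theta=YT^2w+T^2\tilde v\,(v+\beta\sqrt w)-w(\bar p+\tilde p)(p+\alpha T),
\]
so $\|\Theta\|_{L^2}\le C|Y|+o(\sqrt S)$. Insert these estimates and Lemma \ref{virial} into \eqref{Rsmall}:
\[
\mathcal R\ge\Big(\frac34-C\kappa-o(1)\Big)S-C\lambda|Y|\sqrt S+c\kappa\frac{Y^2}N .
\]
We have taken $\kappa$ so small that $C\kappa\le\frac14$. Since $N\le\sqrt\eta$, the right-hand side is nonnegative when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Fix $\kappa$ and $\tau$ so that both propositions apply, and take $\eta$ from Proposition \ref{small}. If $S+N^2\le\eta$ and $a\le\eta$, then $\mathcal R\ge0$. If $S+N^2>\eta$, Proposition \ref{large} gives $\mathcal R\ge c'-C\lambda a^2$, where $c'>0$ depends neither on $a$ nor on $m$.

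So for all sufficiently small $a$, inequality \eqref{goal} holds for every competitor. Therefore $E_{per}\ge4a^2=|m^+-m^-|^2$. The last assertion of the theorem follows from Theorem \ref{main}(iii).
\end{proof}

\appendix
\section{Appendix: Notation and known results on eikonal fields}

\begin{itemize}
\item $B_r(x)$ is the open disc, $|U|$ is Lebesgue measure, and $\one_U$ is the characteristic function of $U$.
\item Weak convergence of Radon measures is tested on continuous functions of compact support.
\item A point $z$ belongs to $J_m$ if $m(z+r\,\cdot)$ converges in $L^1_{loc}$, as $r\to0$, to a field with two distinct constant values $m^\pm(z)$ on the half-planes $\{\pm x\cdot n(z)>0\}$. For an eikonal field this limit is a flat wall.
\item For densities, blow-ups of rectifiable measures and covering theorems we refer to \cite[Chapter 2]{AFP}.
\end{itemize}

The two results below were proved for divergence-free fields. We state them after a rotation of the field by $90^\circ$.

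\begin{theorem}[De Lellis and Otto \cite{DO}]\label{DO}
Let $m$ be an eikonal field in $\Om$ such that $\Div\Phi(m)$ is a locally finite measure for every smooth entropy. Then $J_m$ is countably $\Ha$-rectifiable. For every smooth entropy, the restriction of $\Div\Phi(m)$ to $J_m$ is $(\Phi(m^+)-\Phi(m^-))\cdot n\,\Ha\llcorner J_m$, and $\Div\Phi(m)$ vanishes on every Borel subset of $\Om\setminus J_m$ of finite $\Ha$ measure.
\end{theorem}

\begin{theorem}[Jabin, Otto and Perthame \cite{JOP}]\label{JOP}
Let $m$ be an eikonal field in $\R^2$ such that $\Div\Phi(m)=0$ for every smooth entropy. Then $m$ is constant, or $m(x)=\pm(x-x_0)/|x-x_0|$ for some $x_0\in\R^2$.
\end{theorem}

\begin{thebibliography}{99}
\bibitem{ADM} L.~Ambrosio, C.~De Lellis and C.~Mantegazza, {\em Line energies for gradient vector fields in the plane}, Calc. Var. PDE {\bf 9} (1999), 327--355.
\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, Functions of Bounded Variation and Free Discontinuity Problems, Oxford University Press, 2000.
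\bibitem{CDL} S.~Conti and C.~De Lellis, {\em Sharp upper bounds for a variational problem with singular perturbation}, Math. Ann. {\bf 338} (2007), 119--146.
\bibitem{CFL} S.~Conti, I.~Fonseca and G.~Leoni, {\em A $\Gamma$-convergence result for the two-gradient theory of phase transitions}, Comm. Pure Appl. Math. {\bf 55} (2002), 857--936.
\bibitem{DI} C.~De Lellis and R.~Ignat, {\em A regularizing property of the 2D-eikonal equation}, Comm. Partial Differential Equations {\bf 40} (2015), 1543--1557.
\bibitem{DO} C.~De Lellis and F.~Otto, {\em Structure of entropy solutions to the eikonal equation}, J. Eur. Math. Soc. {\bf 5} (2003), 107--145.
\bibitem{DKMO} A.~DeSimone, R.V.~Kohn, S.~M\"uller and F.~Otto, {\em A compactness result in the gradient theory of phase transitions}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 131} (2001), 833--844.
\bibitem{Deu} J.~Deutsch, {\em A note on the recovery sequence in the double gradient model for phase transitions}, arXiv:2510.01893.
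\bibitem{GL} F.~Ghiraldin and X.~Lamy, {\em Optimal Besov differentiability for entropy solutions of the eikonal equation}, Comm. Pure Appl. Math. {\bf 73} (2020), 317--349.
\bibitem{GP} F.~Golse and B.~Perthame, {\em Optimal regularizing effect for scalar conservation laws}, Rev. Mat. Iberoam. {\bf 29} (2013), 1477--1504.
\bibitem{He} J.~Hersch, {\em Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A {\bf 270} (1970), 1645--1648.
\bibitem{IM} R.~Ignat and B.~Merlet, {\em Lower bound for the energy of Bloch walls in micromagnetics}, Arch. Ration. Mech. Anal. {\bf 199} (2011), 369--406.
\bibitem{IMo} R.~Ignat and A.~Monteil, {\em A De Giorgi-type conjecture for minimal solutions to a nonlinear Stokes equation}, Comm. Pure Appl. Math. {\bf 73} (2020), 771--854.
\bibitem{JOP} P.-E.~Jabin, F.~Otto and B.~Perthame, {\em Line-energy Ginzburg--Landau models: zero-energy states}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 1} (2002), 187--202.
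\bibitem{JK} W.~Jin and R.V.~Kohn, {\em Singular perturbation and the energy of folds}, J. Nonlinear Sci. {\bf 10} (2000), 355--390.
\bibitem{KV} M.-J.~Kang and A.~Vasseur, {\em $L^2$-contraction for shock waves of scalar viscous conservation laws}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 34} (2017), 139--156.
\bibitem{LLP} X.~Lamy, A.~Lorent and G.~Peng, {\em On Aviles--Giga limit states with $L^p$ entropy productions}, arXiv:2604.01439.
\bibitem{LM} X.~Lamy and E.~Marconi, {\em Rectifiability of entropy productions for weak solutions of the 2D eikonal equation with supercritical regularity}, preprint.
\bibitem{P0} A.~Poliakovsky, {\em Upper bounds for singular perturbation problems involving gradient fields}, J. Eur. Math. Soc. {\bf 9} (2007), 1--43.
\bibitem{P1} A.~Poliakovsky, {\em On the $\Gamma$-limit of singular perturbation problems with optimal profiles which are not one-dimensional. Part I: The upper bound}, arXiv:1112.2305.
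\bibitem{P2} A.~Poliakovsky, {\em On the $\Gamma$-limit of singular perturbation problems with optimal profiles which are not one-dimensional. Part II: The lower bound}, arXiv:1112.2968.
\end{thebibliography}
\end{document}
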